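# Symplectic capacities of non-symmetric convex bodies and the difference body

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^{2n}$ be a convex body and let $c(K)$ be its Ekeland–Hofer–Zehnder capacity. We use the difference body $K-K$ to prove that the cylindrical capacity of $K$ is at most $40\,c(K)$. Thus the Hofer–Zehnder capacity, the displacement energy and the cylindrical capacity are equivalent on all convex bodies, with a constant independent of the dimension. Gluskin and Ostrover proved this for symmetric bodies, using linear maps. We also show that in general linear maps do not suffice: for them the best constant is $4\log n+O(1)$.

## 1. Introduction.

Comparing different symplectic capacities of a convex body is a basic problem on the border of symplectic and convex geometry. Identify $\mathbb R^{2n}$ with $\mathbb C^n$, let $J$ be multiplication by $i$, and put $\omega(u,v)=\langle Ju,v\rangle$. Let $B$ be the Euclidean unit ball and $Z=\{|z_1|\le1\}$. A *capacity* is a monotone, 2-homogeneous function of sets which is invariant under symplectomorphisms of $\mathbb R^{2n}$ and equals $\pi$ on $B$ and on $Z$. The smallest capacity is the Gromov width. The largest is the cylindrical capacity
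$$
\bar c(K)=\inf\{\pi r^2 \mid \Phi(K)\subset rZ \text{ for some symplectomorphism }\Phi\}.
$$
On convex bodies the Ekeland–Hofer and Hofer–Zehnder capacities have a common value $c(K)$. If $\partial K$ is smooth, it is the least action of a closed characteristic on $\partial K$. The displacement energy $e(K)$ lies between $c(K)$ and $\bar c(K)$; see [H-Z].

It was long conjectured that all capacities coincide on convex bodies; see [V], [O]. Haim-Kislev and Ostrover [HK-O] disproved this. The asymptotic version of the conjecture asks for equivalence up to an absolute constant. Gluskin and Ostrover [G-O] proved that
$$
\bar c(K)\le C\,c(K)\qquad\text{if } K=-K,
$$
and their cylinder is found by a linear symplectic map. Recently the Gromov width of the product of a symmetric body and its polar was computed in [OA].

Much less is known without symmetry. In $\mathbb R^4$ one has $\bar c(K)=c(K)$, by a theorem of Abbondandolo, Edtmair and Kang [A-E-K]. In general, John's theorem shows that any two capacities differ by a factor of at most $4n^2$, and we know of no earlier bound for $\bar c(K)/c(K)$ better than a power of $n$. Passing to $K-K$ is enough to bound capacities by the volume [A-M-O]. It is not enough here, since it can increase every capacity by an unbounded factor (Corollary 2).

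We still compare $K$ with $K-K$, following Rudelson's proof of the $MM^*$-estimate for non-symmetric bodies [R]. There the symmetric theory is applied to $K-K$, the information is carried back to $K$ on a subspace of small codimension, and the few remaining directions are treated separately. In our setting the difference body selects one symplectic plane. Either this plane already gives a good cylinder, or it can be discarded at the cost of a constant factor. In the second case we use it as a space of parameters for a non-linear embedding.

**Theorem 1.** *For every convex body $K\subset\mathbb R^{2n}$,*
$$
c(K)\le e(K)\le\bar c(K)\le40\,c(K).
$$

*Remarks.*

1. We do not decide whether $\bar c(K)=c(K)$ for $n\ge3$.
2. Theorem 1 does not cover the Gromov width. For that capacity we obtain only Corollary 1 below.

The proof has two steps. In Section 2 we show how to discard a plane. In Section 3 we show what a free plane can be used for, by proving the following result, and then we deduce Theorem 1.

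**Theorem 2.** *Let $A\subset\mathbb R^{2m}$ and $D\subset\mathbb R^2$ be convex bodies. Then*
$$
\bar c(A\times D)\le4\,c(A).
$$

In Section 4 we determine what can be achieved by linear maps. Let $\bar c_{\rm lin}(K)$ be the infimum of $\pi r^2$ such that $K\subset x+rSZ$ for some $x\in\mathbb R^{2n}$ and $S\in Sp(2n)$. Let $\underline c_{\rm lin}(K)$ be the maximum of $\pi r^2$ such that $x+rSB\subset K$ for some such $x$ and $S$.

**Theorem 3.** *For every convex body $K\subset\mathbb R^{2n}$,*
$$
\bar c_{\rm lin}(K)\le(4\log n+7)\,c(K)
\qquad\text{and}\qquad
\bar c_{\rm lin}(K)\le2\pi n\,\underline c_{\rm lin}(K).
$$

Every capacity lies between $\underline c_{\rm lin}$ and $\bar c_{\rm lin}$, so we get

**Corollary 1.** *Any two capacities of a convex body in $\mathbb R^{2n}$ differ by a factor of at most $2\pi n$.*

Other estimates in linear symplectic geometry, obtained from the isotropic position, can be found in [B-K]. In Section 5 we show that one body makes both parts of Theorem 3 sharp.

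**Theorem 4.** *Let $\Gamma=\operatorname{conv}\{(e^{i\theta},e^{2i\theta},\dots,e^{ni\theta})\mid\theta\in\mathbb R\}\subset\mathbb C^n$, $n\ge3$. Then $\Gamma-\Gamma\supset\sqrt2\,B$, and*
$$
\bar c_{\rm lin}(\Gamma)=\pi,\qquad
c(\Gamma)\le\frac{\pi}{4\log n-4},\qquad
\underline c_{\rm lin}(\Gamma)\le\frac{2\pi}{n}.
$$

So the embedding in Theorem 1 has to be non-linear. We also find that no capacity satisfies a Rogers–Shephard inequality with an absolute constant.

**Corollary 2.** *For $n\ge 3$ and every capacity $\kappa$,*
$$
\kappa(\Gamma-\Gamma)\ge\tfrac15(\log n-1)\,\kappa(\Gamma).
$$
*If $\kappa\ge c$ on convex bodies, then $\kappa(K-K)\le(16\log n+28)\,\kappa(K)$ for every convex body $K$.*

The logarithm has a combinatorial precedent. Charikar, Makarychev and Makarychev [C-M-M] found a logarithmic gap between the cut norm of a directed graph and the advantage of its best ordering, also by Fourier analysis. For simplices, Haim-Kislev's formula [HK] makes the computation of $c(K)$ an ordering problem of this kind.

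## 2. Difference body estimates.

Let $h_K$ be the support function of $K$. If $0$ is an interior point of $K$, then $K^\circ=\{h_K\le1\}$. For a Lipschitz loop $z:[0,1]\to\mathbb R^{2n}$ put
$$
\mathcal A(z)=\frac12\int_0^1\omega(z,\dot z)\,dt.
$$
We use Clarke's dual action principle [Cl], [A-O] in the following form:
$$
\frac1{4c(K)}=\sup\Big\{\mathcal A(z)\ \Big|\ \int_0^1h_K(\dot z)\,dt\le1\Big\}
=\sup\{\mathcal A(z)\mid \dot z\in K^\circ\text{ a.e.}\}. \tag{1}
$$

The velocity of a loop has mean zero. This is what connects $K^\circ$ with the difference body.

**Lemma 1.** *Let $0$ be an interior point of $K$, and let $\xi$ be a random vector in $K^\circ$ with $\mathbb E\xi=0$. Let $\varphi$ be a random variable on the same probability space.*

*(a) If $0\le\varphi\le1$, then $\mathbb E\,\varphi\xi\in(K-K)^\circ$.*

*(b) If $\varphi$ is complex and $|\varphi|\le1$, then $u=\mathbb E(\operatorname{Re}\varphi)\xi$ and $v=\mathbb E(\operatorname{Im}\varphi)\xi$ satisfy*
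$$
|\omega(u,v)|\le\pi/\bar c_{\rm lin}(K).
$$

*Proof.* For $x\in K$ the weight $1-\langle\xi,x\rangle$ is non-negative and has mean one. Moreover,
$$
\mathbb E\,\varphi\langle\xi,x\rangle=\mathbb E\varphi-\mathbb E\,\varphi\big(1-\langle\xi,x\rangle\big).
$$
In case (a) the left side therefore stays in a fixed interval of length 1 as $x$ runs over $K$. This proves (a).

In case (b) the map $x\mapsto\langle u,x\rangle+i\langle v,x\rangle$ sends $K$ into a disc of radius 1. Suppose $\sigma=|\omega(u,v)|>0$. In a suitable order, the functionals $u/\sqrt\sigma$ and $v/\sqrt\sigma$ are the first two coordinates of a linear symplectic map. Hence $\bar c_{\rm lin}(K)\le\pi/\sigma$. ∎

Put
$$
\beta(K)=\max\{\omega(u,v)\mid u,v\in(K-K)^\circ\}.
$$
For symmetric bodies this is, up to normalization, the quantity used in [G-O]. Let $e_1,\dots,e_n$ be the standard basis of $\mathbb C^n$. After a dilation and a linear symplectic map applied to a maximizing pair, we may assume that
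$$
\beta(K)=1,\qquad e_n,\ Je_n\in(K-K)^\circ. \tag{2}
$$

**Lemma 2.** *Let $n\ge2$ and let $K$ satisfy (2). Let $A$ be the orthogonal projection of $K$ onto $\mathbb C^{n-1}$. Then*
$$
\frac1{c(K)}\le4+\frac9{c(A)}.
$$

*Proof.* Translate $K$ so that $0$ is an interior point. Take a loop with $\dot z\in K^\circ$ and write
$$
z=z'+a\,e_n+b\,Je_n,\qquad z'(t)\in\mathbb C^{n-1},\quad a(t),b(t)\in\mathbb R.
$$
By Lemma 1(a), $\int_E\dot z\,dt\in(K-K)^\circ$ for every measurable $E\subset[0,1]$. Pair this vector with $Je_n$ and with $e_n$ by means of $\omega$. By (2), we get $|\int_E\dot a\,dt|\le1$ and $|\int_E\dot b\,dt|\le1$. Since $z$ is a loop, it follows that
$$
\int\dot a_+=\int\dot a_-\le1,\qquad\int\dot b_+=\int\dot b_-\le1. \tag{3}
$$
Consequently
$$
\int h_K(-\dot a\,e_n)\,dt=\big(h_K(-e_n)+h_K(e_n)\big)\int\dot a_+\le1,
$$
and in the same way $\int h_K(-\dot b\,Je_n)\,dt\le1$.

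On $\mathbb C^{n-1}$ the functions $h_A$ and $h_K$ agree. By subadditivity, $\int h_A(\dot z')\,dt\le3$, and (1) gives
$$
\mathcal A(z')\le\frac9{4c(A)}.
$$
By (3), $a$ stays within $1/2$ of a constant, and $\int|\dot b|\le2$. Thus $|\int a\,db|\le1$, and
$$
\mathcal A(z)=\mathcal A(z')+\int a\,db\le\frac9{4c(A)}+1.
$$
Take the supremum over $z$ and apply (1). ∎

## 3. Proof of the cylindrical estimate.

We first choose a good origin for a closed characteristic.

**Lemma 3.** *Let $A\subset\mathbb R^{2m}$ be a strictly convex body with smooth boundary. After a translation of $A$, there is a smooth periodic curve $\gamma:\mathbb R\to\partial A$ such that for all $t\in\mathbb R$ and $x\in A$*
$$
\omega(\gamma(t),\dot\gamma(t))=1,\qquad
\omega(x,\dot\gamma(t))\le1,\qquad
|\omega(\gamma(t),x)|\le c(A). \tag{4}
$$

*Proof.* Let $\gamma$ be a closed characteristic of action $c(A)$. Its velocity is a positive multiple of $J\nu$, where $\nu$ is the outer normal. Hence
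$$
\omega(\gamma-x,\dot\gamma)\ge0\qquad\text{for }x\in A, \tag{5}
$$
with strict inequality for interior points $x$.

For $o\in\operatorname{conv}\gamma$, the measure $\omega(\gamma-o,\dot\gamma)\,dt/(2c(A))$ is a probability measure on one period. The barycenter of $\gamma$ with respect to it belongs to $\operatorname{conv}\gamma$ and depends continuously on $o$. By Brouwer's theorem, some $o$ is its own barycenter.

This point is interior to $A$. Otherwise it would be an extreme point, so the measure would be concentrated on the set where $\gamma=o$. But its density vanishes there.

Move $o$ to the origin and parametrize $\gamma$ so that $\omega(\gamma,\dot\gamma)=1$. The period is then $T=2c(A)$, and $\int_0^T\gamma\,dt=0$. The second relation in (4) follows from (5).

For $x\in A$ the function $y(t)=\omega(\gamma(t),x)$ is $T$-periodic, has mean zero, and satisfies $\dot y\ge-1$. Thus
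$$
y(t+s)\ge y(t)-s,\qquad y(t-s)\le y(t)+s\qquad(s\ge0).
$$
Averaging over $s\in[0,T]$ gives $|y(t)|\le T/2=c(A)$. ∎

For each $t$, (4) places $A$ over a half-strip in a symplectic plane. A half-strip has infinite area, and this is where the lack of symmetry shows. We shall let $t$ be a coordinate of the free plane and roll the half-strip onto an annulus. The conjugate coordinate will keep the layers apart. Lifting along a parameter and wrapping are familiar tools of symplectic folding [L-M], [S].

*Proof of Theorem 2.* By monotonicity and homogeneity of $c$, we may assume that $A$ is smooth and strictly convex. Let $\gamma$ be given by Lemma 3 and fix $\varepsilon>0$. Denote the coordinates in $\mathbb R^2$ by $(p,t)$, with symplectic form $dp\wedge dt$. After a linear area-preserving map we may assume that
$$
|p|\le\varepsilon/3\quad\text{on }D. \tag{6}
$$

The symplectic complements of the planes $\operatorname{span}(\gamma(t),\dot\gamma(t))$ form a symplectic vector bundle over $\mathbb R$, which is trivial. So there is a smooth path $S(t)\in Sp(2m)$, $t\in\mathbb R$, with
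$$
S(t)e_1=\gamma(t),\qquad S(t)Je_1=\dot\gamma(t).
$$
Put $Q_t(w)=\frac12\omega(S(t)w,\dot S(t)w)$ and define a diffeomorphism of $\mathbb R^{2m}\times\mathbb R^2$ by
$$
\Psi(x,p,t)=(w,\ p+Q_t(w),\ t),\qquad w=S(t)^{-1}x.
$$
It is symplectic, because $x=S(t)w$ implies
$$
\tfrac12\omega(x,dx)+p\,dt=\tfrac12\omega(w,dw)+\big(p+Q_t(w)\big)\,dt.
$$

Write $w=re_1+yJe_1+w'$, where $w'$ is orthogonal to $e_1$ and $Je_1$. Then $r=\omega(x,\dot\gamma(t))$ and $y=\omega(\gamma(t),x)$. By (4),
$$
r\le1,\qquad|y|\le c(A)\qquad\text{on }\Psi(A\times D). \tag{7}
$$
Differentiating $\omega(Sw,S\tilde w)=\omega(w,\tilde w)$ in $t$ shows that the bilinear form $\omega(Sw,\dot S\tilde w)$ is symmetric. Therefore
$$
\frac{\partial Q_t}{\partial r}=\omega(Sw,\dot Se_1)=\omega(x,\dot\gamma)=r,
$$
that is,
$$
Q_t(w)=\tfrac12r^2+R(y,w',t) \tag{8}
$$
for some function $R$.

Let $\ell=2+\varepsilon$ and $Y=c(A)+\varepsilon$. The map
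$$
(r,y)\longmapsto\sqrt{\ell(y+Y)/\pi}\;e^{-2\pi ir/\ell}
$$
carries $dr\wedge dy$ to the standard area form. It sends the strip $|y|<Y$ into a disc of area $2\ell Y$. It identifies two points exactly when they have the same $y$ and their $r$-coordinates differ by a multiple of $\ell$. Let $\Phi$ be $\Psi$ followed by this map in the first two coordinates. By (7), $\Phi$ is a local symplectomorphism on a neighborhood of $A\times D$.

**Claim.** *$\Phi$ is injective on $A\times D$.*

Suppose that two distinct points $(x_1,p_1,t_1)$ and $(x_2,p_2,t_2)$ have the same image. Then they have the same values of $t$, $y$, $w'$ and $p+Q_t(w)$. Their $r$-coordinates differ by a non-zero multiple of $\ell$, say $r_2\le r_1-\ell$. By (7),
$$
r_1+r_2\le2r_1-\ell\le-\varepsilon.
$$
Now (8) gives
$$
p_1-p_2=\tfrac12(r_2^2-r_1^2)=\tfrac12(r_1-r_2)\,|r_1+r_2|\ge\varepsilon.
$$
This contradicts (6) and proves the Claim.

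By compactness, $\Phi$ is a symplectic embedding of a neighborhood of $A\times D$. The extension after restriction principle [E-H], [S, Appendix A] states that a symplectic embedding of a neighborhood of a convex body agrees on that body with a symplectomorphism of the whole space. Hence
$$
\bar c(A\times D)\le2\ell Y=2(2+\varepsilon)(c(A)+\varepsilon).
$$
Let $\varepsilon\to0$. ∎

*Proof of Theorem 1.* Only the last inequality needs a proof. For $n=1$ all three quantities equal the area. Let $n\ge2$ and assume (2). Let $A$ and $D$ be the projections of $K$ onto $\mathbb C^{n-1}$ and onto the last complex line, so that $K\subset A\times D$.

By (2), $D$ lies in a square of area 1. An area-preserving diffeomorphism of the plane maps this square into any disc of larger area, so $\bar c(K)\le1$. By Theorem 2, we also have $\bar c(K)\le4c(A)$. Substituting both bounds into Lemma 2, we obtain
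$$
\frac1{c(K)}\le4+\frac9{c(A)}\le\frac4{\bar c(K)}+\frac{36}{\bar c(K)}=\frac{40}{\bar c(K)}.\qquad∎
$$

## 4. Linear embeddings.

In this section we put $K$ in a symplectic version of John's position. After an affine symplectic map and a dilation,
$$
B\subset K,\qquad\underline c_{\rm lin}(K)=\pi. \tag{9}
$$

**Lemma 4.** *If (9) holds, there is a random unit vector $\xi\in K^\circ$ with $\mathbb E\xi=0$ such that, for an independent copy $\xi'$,*
$$
\mathbb E\,\omega(\xi,\xi')^2\ge\frac1{2n}.
$$

*Proof.* Let $U=\{a\in S^{2n-1}\mid h_K(a)=1\}$. Let $x\in\mathbb R^{2n}$, and let $M$ be a symmetric matrix with $MJ=-JM$. Then $e^{sM}$ is symplectic, and the support function of $sx+e^{sM}B$ at a unit vector $a$ equals
$$
1+s\big(\langle x,a\rangle+\langle Ma,a\rangle\big)+O(s^2).
$$
If the bracket were negative on all of $U$, this ellipsoid would lie in the interior of $K$ for small $s>0$. It could then be enlarged, contrary to (9).

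By separation and Carathéodory's theorem, there is a finitely supported random vector $\xi\in U$ with $\mathbb E\xi=0$ and $\mathbb E\langle M\xi,\xi\rangle=0$ for all such $M$. The second condition says that $\Sigma=\mathbb E\,\xi\otimes\xi$ satisfies $J\Sigma J^T=\Sigma$. Since $\operatorname{tr}\Sigma=1$,
$$
\mathbb E\,\omega(\xi,\xi')^2=\operatorname{tr}(J\Sigma J^T\Sigma)=\operatorname{tr}\Sigma^2\ge\frac1{2n}.\qquad∎
$$

*Proof of Theorem 3.* Assume (9). We begin with the second inequality, using the Gaussian rounding known from proofs of Grothendieck's inequality. Take $\xi$ from Lemma 4 and an independent standard Gaussian vector $g$. For fixed $g$ apply Lemma 1(b) to
$$
\varphi=\frac1{\sqrt2}\big(\operatorname{sgn}\langle g,\xi\rangle+i\operatorname{sgn}\langle Jg,\xi\rangle\big).
$$
For unit vectors $a,a'$ we have
$$
\mathbb E_g\operatorname{sgn}\langle g,a\rangle\operatorname{sgn}\langle Jg,a'\rangle=\frac2\pi\arcsin\omega(a,a').
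$$
Since $s\arcsin s\ge s^2$ on $[-1,1]$, averaging over $g$ gives
$$
\frac\pi{\bar c_{\rm lin}(K)}\ge\mathbb E_g\,\omega(u,v)
=\frac1\pi\,\mathbb E\big[\omega(\xi,\xi')\arcsin\omega(\xi,\xi')\big]\ge\frac1{2\pi n}.
$$
Thus
$$
\bar c_{\rm lin}(K)\le2\pi^2n=2\pi n\,\underline c_{\rm lin}(K). \tag{10}
$$

To prove the first inequality, take a loop with $\dot z\in K^\circ$. We estimate each frequency by Lemma 1, and all of them together by (10). Put
$$
u_k=\int_0^1\dot z\cos2\pi kt\,dt,\qquad v_k=\int_0^1\dot z\sin2\pi kt\,dt.
$$
Parseval's identity gives
$$
\mathcal A(z)=\sum_{k\ge1}\frac{\omega(u_k,v_k)}{\pi k},\qquad
\sum_{k\ge1}|\omega(u_k,v_k)|\le\frac14\int_0^1|\dot z|^2dt\le\frac14. \tag{11}
$$
The last inequality holds because $K^\circ\subset B$.

Let $s_k=|\omega(u_k,v_k)|\,\bar c_{\rm lin}(K)/\pi$. Lemma 1(b) with $\varphi=e^{2\pi ikt}$ shows that $s_k\le1$. By (10) and (11), $\sum s_k\le\pi n/2\le2n$. Therefore
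$$
\bar c_{\rm lin}(K)\,\mathcal A(z)\le\sum_{k\ge1}\frac{s_k}k\le\sum_{k=1}^{2n}\frac1k\le\log n+\frac74.
$$
Now apply (1). ∎

## 5. The convex hull of the moment curve.

*Proof of Theorem 4.* For $a\in\mathbb C^n$ put $P_a(\theta)=\operatorname{Re}\sum_k\bar a_ke^{ik\theta}$, so that $h_\Gamma(a)=\max P_a$. With respect to the uniform measure on the circle, $P_a$ has mean zero and variance $|a|^2/2$. In particular, $0$ is an interior point of $\Gamma$. The oscillation of a function is at least twice its standard deviation. Hence $h_{\Gamma-\Gamma}(a)\ge\sqrt2\,|a|$, which means $\Gamma-\Gamma\supset\sqrt2\,B$.

Clearly $\Gamma\subset Z$. Conversely, suppose that $\omega(u,v)=1$ and that $P_u+iP_v$ takes its values in a disc of radius $r$. The variance of this function is at most $r^2$, so
$$
r^2\ge\tfrac12(|u|^2+|v|^2)\ge\omega(u,v)=1.
$$
Thus $\bar c_{\rm lin}(\Gamma)=\pi$.

Next, put $f_k=1-\frac k{n+1}$ and
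$$
\xi(t)=-2\big(f_ke^{2\pi ikt}\big)_{k=1}^n.
$$
The function $1-P_{\xi(t)}$ is a translate of the Fejér kernel, so it is non-negative. Hence $\xi(t)\in\Gamma^\circ$. Since $\int_0^1\xi\,dt=0$, the function $\xi$ is the velocity of a loop $z$. By the identity in (11),
$$
\mathcal A(z)=\frac1\pi\sum_{k=1}^n\frac{f_k^2}k
\ge\frac1\pi\Big(\sum_{k=1}^n\frac1k-\frac32\Big)\ge\frac{\log n-1}\pi.
$$
The bound for $c(\Gamma)$ follows from (1).

Finally, suppose that $x+rSB\subset\Gamma$ with $S\in Sp(2n)$, and put $\eta=S^T\xi$. Integrating the inequality $\langle\xi,x\rangle+r|\eta|\le1$, we get $r\int_0^1|\eta|\,dt\le1$. For $\tau=1/(2n+2)$ and every $t$,
$$
|\eta(t)|\,|\eta(t+\tau)|\ge\omega(\xi(t),\xi(t+\tau))
=4\sum_{k=1}^nf_k^2\sin\frac{\pi k}{n+1}
\ge\sum_{k=1}^n\sin\frac{\pi k}{n+1}\ge\frac n2.
$$
Here we used $f_k^2+f_{n+1-k}^2\ge1/2$ and $\sin\pi s\ge2\min(s,1-s)$ on $[0,1]$. By the inequality between the arithmetic and geometric means, $\int_0^1|\eta|\,dt\ge\sqrt{n/2}$. Hence $\pi r^2\le2\pi/n$. ∎

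*Proof of Corollary 2.* By Theorem 4, $\kappa(\Gamma-\Gamma)\ge2\pi$. By Theorems 1 and 4,
$$
\kappa(\Gamma)\le\bar c(\Gamma)\le\frac{10\pi}{\log n-1}.
$$
This proves the first statement. If $K\subset x+rSZ$, then $K-K\subset2rSZ$. So $\kappa(K-K)\le4\bar c_{\rm lin}(K)$, and the second statement follows from Theorem 3. ∎
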